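\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dc}{dc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\tU}{\widetilde U}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\fs}{\mathfrak s}
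\newcommand{\ft}{\mathfrak t}

\begin{document}

\title[Euler--Poisson in $2D$ without localization or neutrality]{The Euler--Poisson system in $2D$: global stability without localization or neutrality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the constant equilibrium of the two-dimensional Euler--Poisson system for electrons is globally stable under all irrotational perturbations for which $n-1$ and $\nabla v$ are small in an unweighted Sobolev space. The perturbation need not be localized, neutral, or of finite energy. The highest Sobolev norm stays bounded for all time, and the solution scatters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the electron Euler--Poisson system in the plane,
\begin{equation}\label{EP}
\begin{split}
\partial_tn+\dv(nv)&=0,\\
\partial_tv+v\cdot\nabla v+n^{-1}\nabla p(n)&=E,\\
\dv E=n-1,\qquad \curl E&=0,
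\end{split}
\end{equation}
near the equilibrium $(n,v,E)=(1,0,0)$. It describes a gas of electrons with density $n$ and velocity $v$, moving through a fixed uniform background of ions under the electrostatic force $E$. The pressure $p$ is any smooth function with $p'(1)>0$. We choose units in which $p'(1)=1$ and the plasma frequency is $1$.

Without the field, small disturbances of a compressible gas can break down in finite time \cite{Sid}. With the field, irrotational disturbances obey a Klein--Gordon equation at the linear level. Guo \cite{Guo} used this to construct global solutions in $3D$. Germain, Masmoudi and Pausader \cite{GMP} removed his neutrality assumption $\int(n-1)\,dx=0$, and suggested that it might also be removable in $2D$.

In $2D$, after work of Jang \cite{Jang} on radial flows and of Jang--Li--Zhang \cite{JLZ} on wave operators, global stability was proved by Ionescu--Pausader \cite{IP} and by Li--Wu \cite{LW}. Both treat localized, neutral data. In \cite{IP} the data are also small in $H^{30}$, and this norm is allowed to grow like $(1+t)^{1/100}$. The weakest localization that we know of is due to Hou and Yin \cite{HY}. For quadratic quasilinear Klein--Gordon equations in $2D$ they obtain the lifespan $e^{c/\epsilon^2}$ for data of size $\epsilon$ in a Sobolev space, and global existence if a norm with weight $\jb{x}^a$, $a>0$, is also small. They point out that these results apply to \eqref{EP}. To our knowledge, global existence in $2D$ has remained open both for data without a weight and for charged data. We prove it when both restrictions are dropped.

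\medskip

If one only knows that $\nabla E\in L^2$, then $n$ determines $E$ up to a function of $t$. Changing this function amounts to passing to an accelerated frame. We fix the frame by requiring
\begin{equation}\label{frame}
\partial_tE+v\cdot\nabla E+v\in L^\infty_{\rm loc}(\R;L^6(\R^2)),
\end{equation}
which is automatic for smooth solutions of finite energy. By an \emph{irrotational solution} we mean a locally Lipschitz solution of \eqref{EP}--\eqref{frame} with $\curl v=0$ and $\nabla E(t)\in L^2$.

\begin{theorem}\label{Main}
Let $N\ge30$ be an integer. There are $\epsilon_0,C>0$, depending only on $N$ and $p$, with the following property. Assume that $\curl v_0=\curl E_0=0$, $\dv E_0=n_0-1$, $\nabla E_0\in L^2$, and
\begin{equation*}
\epsilon:=\|n_0-1\|_{H^N}+\|\nabla v_0\|_{H^{N-1}}\le\epsilon_0.
\end{equation*}
Then there is a unique irrotational solution on $\R\times\R^2$ with data $(n_0,v_0,E_0)$ such that
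\begin{equation}\label{bound}
\sup_{t\in\R}\big(\|n(t)-1\|_{H^N}+\|\nabla v(t)\|_{H^{N-1}}\big)+\|(n-1,\nabla v)\|_{L^3_tL^\infty_x}\le C\epsilon .
\end{equation}
As $t\to\pm\infty$, we have $\|(n-1,\nabla v)(t)\|_{L^\infty}\to0$. Moreover, if $X_t$ is the inverse of the map $x\mapsto x+E(t,x)$, there are solutions $\varrho_\pm$ of $(\partial_t^2-\Delta+1)\varrho_\pm=0$ with
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|(n(t)-1)\circ X_t-\varrho_\pm(t)\|_{H^N}+\|(\dv v(t))\circ X_t+\partial_t\varrho_\pm(t)\|_{H^{N-1}}=0.
\end{equation}
\end{theorem}

\begin{remark}\label{Rem}
(i) A field $E_0$ as in the theorem always exists. If $v_0,E_0\in L^q$ for some $q\in(2,\infty)$, the same holds at all times, so $E$ is the usual Coulomb field vanishing at infinity. This covers localized charged perturbations, whose energy is infinite.

(ii) If $v_0,E_0\in L^2$, then $X_t$ can be omitted in \eqref{scat}, provided $N$ is replaced there by any $s\in[1,N)$.

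(iii) The Lebesgue exponent $2$ is sharp. For every $k$ and every $q>2$, there are solutions for which $(n-1,\nabla v)$ starts arbitrarily small in $W^{k,q}$ and reaches a fixed size.

(iv) Irrotationality is necessary for the return to equilibrium, because $n^{-1}\curl v$ is transported. We prove nothing about rotational flows. The value $N=30$ is that of \cite{IP}. It exceeds the regularity used in \cite{HY}, and we do not expect it to be optimal.
\end{remark}

There are three obstacles.
\begin{enumerate}
\item The fields $v$ and $E$ may be unbounded. We remove them from the equation by using $y=x+E(t,x)$ as the space variable. This is a Legendre transformation, like the geostrophic coordinates of \cite{Hos}; in $1D$ it is the mass coordinate. In the variable $y$ the particles no longer oscillate at first order. They move with a drift $\beta$ that is quadratic and has a null structure.

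\item After a normal form, the energy estimate at a high frequency $\lambda$ contains $\iint|U_{\rm low}|^2|U_\lambda|^2$, where $U$ is the unknown. The usual bound requires the $L^2_tL^\infty_x$ Strichartz estimate, which fails by a logarithm in $2D$ (compare \cite{MS}). This is the source of the lifespan in \cite{HY}. We use instead that fast waves overtake slow ones, so that their product lies in $L^2_{t,x}$. This must be proved for the variable coefficient flow, with no loss in $\lambda$. We deduce it from the charge current, which is exactly conserved by a complex Klein--Gordon field in any metric.

\item At low frequencies the cubic term $\beta\cdot\nabla U$ is critical for the Schr\"odinger scaling, so not even a logarithm can be lost. The null structure of $\beta$ and the same bilinear estimate give exactly what is needed.
\end{enumerate}

Several ideas come from earlier work. The normal form is Shatah's \cite{Sha}. Its use in quasilinear energy estimates follows \cite{HITW,AD}; see \cite{HY,HIT} for Klein--Gordon equations. The strategy of treating nonlocalized data by bilinear estimates that are derived from density--flux identities, uniformly over translations, is due to Ifrim and Tataru \cite{IT1,IT2}. See also \cite{IPT} for gravity waves. The interaction functional that we use is the one in \cite{PV} and in the div--curl lemma of \cite{WZ}.

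In Section~\ref{S2} we change variables, state two a priori estimates, and deduce Theorem~\ref{Main}. The energy estimate is proved in Section~\ref{S3} and the dispersive estimate in Section~\ref{S4}. Section~\ref{S5} contains the lemmas used in both, including the bilinear estimate.

\section{Main definitions and propositions}\label{S2}

The letters $\kappa,\lambda,\mu,\nu$ denote dyadic numbers. Fix a smooth radial $\varphi$ that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Let $P_{\le\kappa}=\varphi(D/\kappa)$, $P_{>\kappa}=1-P_{\le\kappa}$, $P_\kappa=P_{\le\kappa}-P_{\le\kappa/2}$, and $f_\kappa=P_\kappa f$. Write $\Lambda=\sqrt{1-\Delta}$, $f^+=f$, $f^-=\bar f$, and let $\tau_h$ denote translation by $h\in\R^2$.

We identify multipliers with their symbols. We write $m\in\cS^d$ if $|\partial^am|\lesssim|\xi|^{-|a|}\jb{\xi}^d$ for $|a|\le10$. The letter $\cR$ denotes any multiplier that is homogeneous of degree $0$ and smooth away from the origin. The bilinear multiplier with symbol $\ft(\zeta,\xi)$ is $T_\ft(f,g)$, where $\zeta$ is the frequency of $f$. Space-time norms and integrals $\iint$ are taken over $[0,T]\times\R^2$. Implicit constants may depend on $N$ and $p$, but never on $T$.

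\medskip

Consider an irrotational solution with $\|n-1\|_{H^N}+\|\nabla v\|_{H^{N-1}}$ small. With $D_t=\partial_t+v\cdot\nabla_x$ and $(\nabla z)_{ij}=\partial_iz_j$, set
\begin{equation*}
\ell=\log n,\quad \dot\ell=D_t\ell=-\dv v,\quad A=\nabla_xE,\quad B=\nabla_xv,\quad \beta=D_tE+v.
\end{equation*}
The matrices $A$ and $B$ are symmetric. For a matrix $Y$ let $\dc Y=(\tr Y,Y_{12}-Y_{21})$, so that $\dc\nabla z=(\dv z,\curl z)$. Since $D_t\tr A=-(1+\tr A)\tr B$, we find
\begin{equation}\label{beta}
\nabla_x\beta=D_tA+BA+B,\qquad \dc\nabla_x\beta=\mathcal Q(B,A):=\dc(BA)-(\tr A\tr B,0).
\end{equation}
The divergence of the momentum equation gives $D_t\dot\ell=\dv_x(p'(n)\nabla_x\ell)-(n-1)+|B|^2$.

Since $\|A\|_{H^N}=\|n-1\|_{H^N}$ is small, $x\mapsto y=x+E(t,x)$ is a diffeomorphism. Composition with it or its inverse is bounded on $H^s$ for $0\le s\le N$. From now on all functions are functions of $(t,y)$, and $\nabla,\partial_t$ refer to these variables. Then
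\begin{equation*}
\nabla_x=(I+A)\nabla,\qquad D_t=\partial_t+\beta\cdot\nabla,
\end{equation*}
and we obtain
\begin{equation}\label{sys}
D_t\ell=\dot\ell,\qquad D_t\dot\ell=\partial_j(G_{jk}\partial_k\ell)-\ell+Q,
\end{equation}
where
\begin{equation*}
G=p'(n)(I+A)^2,\qquad Q=|B|^2-(e^\ell-1-\ell)-p'(n)(\partial_jA_{ij})(\delta_{ik}+A_{ik})\partial_k\ell .
\end{equation*}
Let $\mathbf R$ be the matrix of multipliers $\cR$ that recovers $\nabla z$ from $\dc\nabla z$. Then
\begin{equation}\label{hodge}
\nabla z=\mathbf R\dc(\nabla_xz)-\mathbf R\dc(A\nabla z).
\end{equation}
For $z=E,v,\beta$, the quantity $\dc\nabla_xz$ equals $(e^\ell-1,0)$, $(-\dot\ell,0)$, $\mathcal Q(B,A)$ respectively. Thus $A$, $B$, $\beta$ are determined by $(\ell,\dot\ell)$, and \eqref{sys} is a closed system. The unknown $U=\ell+i\Lambda^{-1}\dot\ell$ satisfies
\begin{equation}\label{equiv}
\|U(t)\|_{H^N}\approx\|n(t)-1\|_{H^N_x}+\|\nabla_x v(t)\|_{H^{N-1}_x},
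\end{equation}
\begin{equation}\label{eqU}
(\partial_t+i\Lambda)U=i\Lambda^{-1}\Gamma-\cM(\beta,U),
\end{equation}
where
\begin{equation*}
\Gamma=\partial_j((G-I)_{jk}\partial_k\ell)+Q,\qquad \cM(\beta,f)=\beta\cdot\nabla\Re f+i\Lambda^{-1}(\beta\cdot\nabla\Lambda\Im f).
\end{equation*}

A superscript $(k)$ denotes the part of an expression that is $k$-linear in $U^\pm$. Thus $A^{(1)}=\nabla^2\Delta^{-1}\ell$, $B^{(1)}=-\nabla^2\Delta^{-1}\dot\ell$, $\beta^{(1)}=0$, and $\beta^{(2)}=\beta^{(2)}(U,U)$ is the $L^6$ field with $\dc\nabla\beta^{(2)}=\mathcal Q(B^{(1)},A^{(1)})$. If $\omega=\zeta/|\zeta|$ and $\omega'=\xi/|\xi|$, then
\begin{equation*}
\mathcal Q(\omega\otimes\omega,\omega'\otimes\omega')=(\omega\wedge\omega')\,(-\omega\wedge\omega',\,\omega\cdot\omega'),\qquad
\omega\wedge\omega'=\frac{(\zeta+\xi)\wedge\omega'}{|\zeta|}=\frac{\omega\wedge(\zeta+\xi)}{|\xi|}.
\end{equation*}
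Hence the inverse derivative in $\beta^{(2)}$ can be placed on either input. There are two representations, as finite sums with $m_i\in\cS^1$:
\begin{equation}\label{null}
\beta^{(2)}(f,g)=\sum\cR\big(|\nabla|^{-1}m_1f^\pm\cdot m_2g^\pm\big)=\sum\cR\big(m_1f^\pm\cdot|\nabla|^{-1}m_2g^\pm\big).
\end{equation}

The term $\Gamma^{(2)}$ is a finite sum of products $m_1U^{\iota_1}\cdot m_2U^{\iota_2}$ with $m_i\in\cS^2$ and $\iota_i\in\{+,-\}$. We remove it by the normal form
\begin{equation}\label{NF}
\tU=U-\Lambda^{-1}\sum T_{1/\Phi}(m_1U^{\iota_1},m_2U^{\iota_2}),\qquad \Phi=\Lambda(\zeta+\xi)-\iota_1\Lambda(\zeta)-\iota_2\Lambda(\xi).
\end{equation}

Let $M=N-6$, and define
\begin{equation*}
[w]^2=\|w\|_{L^\infty L^2}^2+\sup_h\iint|(\partial_t+i\Lambda)w|\,|\tau_hw|,\qquad b_\kappa=[\tU_\kappa],
\end{equation*}
\begin{equation*}
Z_0(T)^2=\sum_\kappa\jb{\kappa}^{2M}\big(\jb{\kappa}^2b_\kappa^2+\|\tU_\kappa\|_{L^3L^6}^2\big),\qquad
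Z(T)=\|U\|_{L^\infty H^N}+\|U\|_{L^3W^{M,6}}+Z_0(T).
\end{equation*}
The interaction of a function $w$ with the part of the solution at frequency $\kappa$ is measured by
\begin{equation*}
I_\kappa(w)=\sup_{\sigma>0,\,h}\ \sigma^{-1}\iint\tau_h\big(k_\sigma*|\tU_\kappa|^2\big)\,|w|^2,\qquad k_\sigma(y)=\sigma^2\jb{\sigma y}^{-4}.
\end{equation*}
Note that $I_\kappa^{1/2}$ is a translation invariant seminorm.

We call a solution \emph{smooth} if $(n-1,v,E)\in C([0,T];H^\infty)$. In the rest of the paper, except in Section~\ref{S21}, we consider a smooth irrotational solution for which the right side of \eqref{equiv} is small and
\begin{equation}\label{boot}
Z(T)\le\ve,\qquad \|U(0)\|_{H^N}\lesssim\epsilon\le\ve,
\end{equation}
with $\ve$ sufficiently small. The small absolute dyadic constant $c_0$ is fixed in Lemma~\ref{Trans}.

\begin{proposition}\label{Energy}
Under \eqref{boot},
\begin{equation*}
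\sum_{\lambda\ge1}\lambda^{2N}\|U_\lambda\|_{L^\infty L^2}^2\lesssim\epsilon^2+\ve^3,\qquad
\sum_{\lambda\ge1}\lambda^{2N}\sum_{\kappa\le c_0}I_\kappa(U_\lambda)\lesssim\ve^4 .
\end{equation*}
\end{proposition}

\begin{proposition}\label{Disp}
Under \eqref{boot}, $Z_0(T)\lesssim\epsilon+\ve^3$. Moreover, for all $0\le t_1<\dots<t_J\le T$,
\begin{equation}\label{var}
\sum_j\|e^{it_{j+1}\Lambda}\tU(t_{j+1})-e^{it_j\Lambda}\tU(t_j)\|_{L^2}^2\lesssim\ve^6.
\end{equation}
\end{proposition}

To keep track of nonlinear terms, let $\alpha(t)=\|U(t)\|_{W^{M,6}}$, so that $\|\alpha\|_{L^3\cap L^\infty}\lesssim\ve$. For $1\le k\le4$ and an integer $s\ge7$, we write $f\in\cO_k^s$ if at every time
\begin{equation*}
\begin{split}
\|f\|_{W^{s,q}}&\lesssim\ve\alpha^{k-1}\quad\text{for }\ 6/\min(k+2,5)\le q\le2,\\
\|f\|_{W^{s-6,q}}&\lesssim\alpha^k\quad\text{for }\ \max(6/k,2)\le q\le6 .
\end{split}
\end{equation*}
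The next lemma is proved in Section~\ref{S5}. It consists of fixed-time estimates and uses only that $\|U(t)\|_{H^N}\le\ve$.

\begin{lemma}\label{Exp}
(i) We have $\cO^s_{k+1}\subset\cO^s_k$, and multipliers in $\cS^d$ map $\cO_k^s$ to $\cO_k^{s-d}$. For $s\ge14$, products map $\cO_k^s\times\cO^s_{k'}$ to $\cO^s_{\min(k+k',4)}$.

(ii) We have $A,G-I\in\cO_1^N$, $B\in\cO_1^{N-1}$, $\nabla\beta,Q\in\cO_2^{N-1}$, and
\begin{gather*}
A-A^{(1)}-A^{(2)},\quad G-I-G^{(1)}-G^{(2)}\in\cO_3^N,\\
B-B^{(1)}-B^{(2)},\quad \nabla(\beta-\beta^{(2)})\in\cO_3^{N-1},\qquad Q-Q^{(2)}-Q^{(3)}\in\cO_4^{N-1}.
\end{gather*}
The entries of $A^{(2)},G^{(2)}$ are finite sums of terms $\cR(\cR\ell\cdot\cR\ell)$, and those of $B^{(2)},\nabla\beta^{(2)}$ of terms $\cR(\cR\ell\cdot\cR\dot\ell)$. Also $Q^{(2)}$ and $Q^{(3)}$ are finite sums of terms $m_1U^\pm\cdot m_2U^\pm$ and $m_1U^\pm\cdot\cR(m_2U^\pm\cdot m_3U^\pm)$, with $m_i\in\cS^1$.

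(iii) $\|\beta\|_{W^{N-1,6}}\lesssim\ve\alpha$ and $\|\beta\|_{L^\infty}\lesssim\ve^{1/2}\alpha^{3/2}$.

(iv) $(\partial_t+i\Lambda)U\in\cO_2^{N-1}$, $\tU-U\in\cO_2^{N-3}$, and $(\partial_t+i\Lambda)\tU+\cM(\beta,U)\in\cO_3^{N-4}$.
\end{lemma}

\subsection{Proof of Theorem \ref{Main}}\label{S21}

The system is invariant under $(t,v)\mapsto(-t,-v)$, so it suffices to consider $t\ge0$.

\smallskip
{\bf Step 1.} Assume first that $(n_0-1,v_0,E_0)\in H^\infty$. With $\partial_tE=-\nabla\Delta^{-1}\dv(nv)$, the system is symmetrizable hyperbolic up to terms of order zero. It has a smooth local solution, which continues as long as $n$ stays near $1$ and $\|(n,v)\|_{W^{1,\infty}}$ stays bounded; see \cite{Kato} and \cite[Section 3]{IP}. The conserved energy bounds $\|(v,E)\|_{L^2}$. By \eqref{equiv}, it therefore suffices to keep $\|U\|_{H^N}$ small.

The function $Z$ is continuous. Indeed, each term in $Z_0$ is continuous in $T$, and the sum converges locally uniformly because $\tU\in C^1H^\infty$. Also $Z(0)\lesssim\epsilon$. By the two propositions, Lemma~\ref{Exp}(iv) and the Littlewood--Paley inequality, \eqref{boot} implies $Z(T)\lesssim\epsilon+\ve^{3/2}$. Taking $\ve$ to be a large multiple of $\epsilon$, we conclude that the solution is global and that $Z\lesssim\epsilon$. In particular \eqref{bound} holds.

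\smallskip
{\bf Step 2.} For general data, choose curl-free $v_0^j,E_0^j\in H^\infty$ such that $\nabla v_0^j\to\nabla v_0$ in $H^{N-1}$, $\nabla E^j_0\to\nabla E_0$ in $H^N$, and $(v_0^j,E_0^j)(0)=(v_0,E_0)(0)$. To do this, first truncate the gradients in frequency. Then correct the value at the origin by a vector $a$, by adding
\begin{equation*}
J^{-1}\sum_{i=1}^J\nabla\big(\varphi(2^{-i}x)\,a\cdot x\big)
\end{equation*}
with $J$ large. The gradient of this field is $O(|a|J^{-1/2})$ in $H^N$. Set $n_0^j=1+\dv E_0^j$.

Along particle paths we have
\begin{equation}\label{ODE}
D_tv=E-p'(n)\nabla_x\ell,\qquad D_tE=\beta-v .
\end{equation}
Since $\beta^j$, $\nabla_x\ell^j$, $\nabla_x v^j$ and $\nabla_x E^j$ are uniformly bounded, the solutions from Step 1 are locally uniformly bounded and Lipschitz. A subsequence converges locally uniformly, together with several space derivatives, to an irrotational solution satisfying \eqref{bound}. For each $t$, $U^j(t)\rightharpoonup U(t)$ in $H^N$. By Rellich's theorem and Lemma~\ref{Phase}(i), also $\tU^j(t)\rightharpoonup\tU(t)$. So \eqref{var}, the first bound of Proposition~\ref{Energy}, and $\alpha\in L^3$ pass to the limit.

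The function $\alpha$ is Lipschitz, because $\partial_tU\in L^\infty H^{N-1}$. Hence $\alpha(t)\to0$, and $(n-1,A,B)\to0$ in $L^\infty$. It also follows that $\tU-U\to0$ in $L^2$ and $n-1-\ell\to0$ in $H^N$. By \eqref{var}, $e^{it\Lambda}U(t)$ converges in $L^2$. Since $\sum_{\lambda\ge1}\lambda^{2N}\|U_\lambda\|^2_{L^\infty L^2}<\infty$, it converges in $H^N$. This is \eqref{scat}.

\smallskip
{\bf Step 3.} Let $\delta$ denote the difference of two solutions that have the same data and satisfy \eqref{bound}, each written in its own variable $y$. By \eqref{hodge} and the Sobolev inequality,
\begin{equation*}
\|\delta A\|_{H^1}+\|\delta B\|_{L^2}+\|\nabla\delta\beta\|_{L^{3/2}\cap L^2}+\|\delta\beta\|_{L^6}\lesssim\|\delta U\|_{H^1}.
\end{equation*}
Thus $(\delta\ell,\delta\dot\ell)$ solves \eqref{sys}, with the coefficients of one of the solutions and with $Q$ replaced by source terms in both equations, of size $O(\|\delta U\|_{H^1})$ in $H^1\times L^2$. Gronwall's inequality for $\int(\delta\dot\ell)^2+G\nabla\delta\ell\cdot\nabla\delta\ell+(\delta\ell)^2$ gives $\delta U=0$. Then \eqref{ODE} determines $v$ and $E$ as functions of $y$, and $x=y-E$. This proves uniqueness. \qed

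\smallskip
We now justify Remark~\ref{Rem}. Part (i) follows from \eqref{ODE}, since \eqref{beta} gives $\beta\in L^q$ for all $q>2$. In case (ii) the correction in Step 2 can be omitted, so $E$ is bounded in $L^2$. Then $\|E\|_{L^\infty}^2\lesssim\|E\|_{L^2}\|A\|_{L^\infty}\to0$. This removes $X_t$ in $L^2$, and we interpolate with \eqref{bound}. For (iii), take $N\ge k+3$ and a solution with $\epsilon>0$. By interpolation, $(n-1,\nabla v)$ tends to $0$ in $W^{k,q}$. Now reverse time.

\section{Proof of Proposition \ref{Energy}}\label{S3}

\subsection{Function spaces}

Let $\mathfrak V$ be the set of all translates of the functions
\begin{equation*}
\ve^{-2}m_0\big(m_1\tU^\pm\cdot m_2\tU^\pm\big),
\end{equation*}
where $m_0$ ranges over the unit ball of $\cS^0$, and $m_1,m_2$ over that of $\cS^{12}$. Define
\begin{equation*}
\|w\|_\cX^2=\|w\|_{L^\infty L^2}^2+\sup_{V\in\mathfrak V}\iint|V||w|^2,\qquad \|F\|_{\cX'}=\sup_{\|w\|_\cX\le1}\iint|F||w|.
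\end{equation*}
These norms are monotone and translation invariant, so convolution with an integrable kernel is bounded on them. Since $\mathfrak V$ is bounded in $L^{3/2}L^3$,
\begin{equation}\label{crude}
\|w\|_\cX\lesssim\|w\|_{L^\infty L^2}+\|w\|_{L^3L^6},\qquad\|F\|_{\cX'}\le\|F\|_{L^1L^2}.
\end{equation}

We say that $V$ is of \emph{type II} if $\iint|V||w|^2\lesssim\ve^2\|w\|_\cX^2$ for all $w$. We say that $a$ is of \emph{type I} if $\|a\|_{L^\infty}\lesssim\ve$ and $|a|^2$ is of type II. Both properties are preserved by convolution with kernels of mass $O(1)$. A product of two functions of type I is of type II. For $a$ of type I and $V$ of type II, with $L^2=L^2_{t,y}$,
\begin{equation}\label{map}
\|aw\|_{\cX\cap L^2}\lesssim\ve\|w\|_\cX,\qquad\|aF\|_{\cX'}\lesssim\ve\|F\|_{L^2+\cX'},\qquad\|Vw\|_{\cX'}\lesssim\ve^2\|w\|_\cX .
\end{equation}

\begin{lemma}\label{Types}
The following functions are of type I: $mU^\pm$ for $m\in\cS^{12}$; $\partial^a\beta$ and $\partial^a(G-I)$ for $|a|\le12$.

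The following functions are of type II: $m_0(m_1U^\pm\cdot m_2U^\pm)$ for $m_0\in\cS^0$, $m_i\in\cS^{12}$; $\nabla\beta$; $\nabla(G-G^{(1)})$; $\partial_tG-(\partial_tG)^{(1)}$; and $m(\partial_t\pm i\Lambda)U^\pm$ for $m\in\cS^{10}$.
\end{lemma}

\begin{proof}
A function of size $O(\ve^2)$ in $L^1L^\infty$ is of type II. Hence elements of $\cO_3^7$ are of type II. For the same reason, $\beta$ and the elements of $\cO_2^7$ are of type I; see Lemma~\ref{Exp}(iii).

With $\tU$ in place of $U$, the first claim in each list holds by the definition of $\mathfrak V$. The differences lie in $\cO_2^{N-15}$ and $\cO_3^{N-15}$ respectively. The claims about $\beta$ and $G$ now follow from Lemma~\ref{Exp}(ii). For $\partial_tG$ we also use $\partial_tG=D_tG-\beta\cdot\nabla G$ and $D_tA=\nabla_x\beta-BA-B$.

For the last claim we use \eqref{eqU}. A multiplier in $\cS^d$, $d\ge0$, is a finite sum of operators $m_0\partial^a$ with $m_0\in\cS^0$ and $|a|\le d$. So Leibniz' rule handles $m\Lambda^{-1}\Gamma^{(2)}$, while $\Gamma-\Gamma^{(2)}\in\cO_3^{N-2}$. In $\cM(\beta,U)$, write
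\begin{equation*}
\beta\cdot\nabla z=\Lambda^{-2}\dv\Lambda^2(\beta z)-z\dv\beta,\qquad z\in\{\ell,\dot\ell\}.
\end{equation*}
The last term is in $\cO_3^{N-1}$. The operator $m_0\Lambda^{-2}\partial_j$ has an integrable kernel. So the first term contributes averages of translates of products $\partial^a\beta\cdot m'U^\pm$ with $|a|\le12$ and $m'\in\cS^{12}$.
\end{proof}

\subsection{Renormalization}

Fix $\lambda\ge1$ and $0<\theta\le1$. A \emph{cutoff} is a scalar multiplier $\psi$, supported in $|\xi|\approx\lambda$, whose kernel satisfies $\int|\check\psi(h)|(1+\theta\lambda|h|)^2\,dh\lesssim1$. For $w$ at frequency $\approx\lambda$ we write $w^*=|w|+\lambda^{-1}(|\nabla w|+|\Lambda w|)$.

\begin{lemma}\label{Law}
There is a sequence $\gamma_\lambda\ge\lambda^{-1}$ with $\sum_{\lambda\ge1}\gamma_\lambda^2\lesssim1$ such that the following holds, with
\begin{equation*}
D=D_\lambda:=\sum_{\lambda'\approx\lambda}\|U_{\lambda'}\|_\cX+\ve\lambda^{-N}\gamma_\lambda .
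\end{equation*}
If $\chi$ is a cutoff and $w=\chi U$, then
\begin{equation}\label{law}
\partial_t\big(\lambda^{-1}\Re(\bar w\Lambda w)+\mathsf m'\big)+\dv\big(\lambda^{-1}\Im(\bar w\nabla w)+\mathsf j'\big)=\mathsf r,
\end{equation}
where $|\mathsf m'|+|\mathsf j'|\lesssim w^*g+g^2$ for some $g\ge0$, and
\begin{equation*}
\|g\|_{L^2_{t,y}}\lesssim\theta^{-1}\ve D,\qquad\|\mathsf m'\|_{L^\infty L^1}+\|\mathsf r\|_{L^1_{t,y}}\lesssim\theta^{-3}\ve D^2.
\end{equation*}
\end{lemma}

\begin{proof}
Let $c$ be a small absolute dyadic constant. Set $\bu=(\ell,\lambda^{-1}\dot\ell)$, $\beta_*=P_{\le c\lambda}\beta$, $G_*=P_{\le c\lambda}G$, and
\begin{equation*}
\cD=\partial_t+\beta_*\cdot\nabla,\qquad
\cL=\begin{pmatrix}0&\lambda\\ \lambda^{-1}(\dv G_*\nabla-1)&0\end{pmatrix},\qquad \cK=\cD-\cL .
\end{equation*}
Let $\cL_0,\cK_0$ be the same operators with $\beta=0$ and $G=I$, and let $\cK'=\cK-\cK_0$. The rank one projections $\pi_\iota=\frac12(1+i\iota\Lambda^{-1}\cL_0)$ satisfy $\cL_0\pi_\iota=-i\iota\Lambda\pi_\iota$. We will construct a complex approximate solution of $\cK\bw=0$ that is close to
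\begin{equation*}
\bw^0=2\pi_+\chi\bu=(w,-i\lambda^{-1}\Lambda w),
\end{equation*}
and then use its charge.

The functions on which these operators act below have frequency $\approx\lambda$, so that $\lambda^{-1}\nabla$ acts through an integrable kernel. Consequently $\lambda^{-1}\cL$ is bounded on $\cX$, $L^2$ and $\cX'$, while $\lambda^{-1}(\cL-\cL_0)$ and $\lambda^{-1}\cK'$ obey the first two bounds in \eqref{map}. Since $[\cD,\partial_j]=-\partial_j\beta_*\cdot\nabla$, Lemma~\ref{Types} also gives
\begin{equation}\label{DL}
\lambda^{-1}[\cD,\cL]=\begin{pmatrix}0&0\\ \lambda^{-2}\dv\big(P_{\le c\lambda}(\partial_tG)^{(1)}\big)\nabla&0\end{pmatrix}+\mathcal E,\qquad\|\mathcal E\mathbf f\|_{\cX'}\lesssim\ve^2\|\mathbf f\|_\cX .
\end{equation}

\smallskip
{\bf Step 1. Two kinds of quadratic terms.}
A \emph{low-high term} is $T_\ft(a,\bu)$, where $a=\cR U^{\iota_0}$ and the matrix symbol $\ft$ is supported in $|\zeta|\le2c\lambda$, $|\xi|\approx\lambda$. Decompose $\ft$ by an inhomogeneous dyadic partition in $\zeta$, with pieces indexed by $1\le\mu\lesssim\lambda$ and kernels $K_\mu$. Then
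\begin{equation}\label{ker}
T_\ft(a,\bu)(y)=\sum_\mu\int K_\mu(h,h')\,a^\mu(y-h)\,\bu_*(y-h')\,dh\,dh'.
\end{equation}
Here $a^\mu$ and $\bu_*=\psi_*\bu$ are slightly enlarged frequency localizations. Thus $\|\bu_*\|_\cX\lesssim D$, the function $\mu^{12}a^\mu$ is of type I, and $\mu^{10}(\partial_t+i\iota_0\Lambda)a^\mu$ is of type II. We write $\ft\in\Sigma^{d,j}$ if
\begin{equation*}
\int|K_\mu(h,h')|(1+\theta\lambda|h'|)\,dh\,dh'\lesssim\theta^{-1}\lambda^d\mu^j\qquad\text{for all }\mu.
\end{equation*}
This weighted norm is submultiplicative. In particular, multiplication by a symbol with $|\partial_\zeta^a\partial_\xi^b(\cdot)|\lesssim\jb{\zeta}^{j'-|a|}\lambda^{d'-|b|}$ maps $\Sigma^{d,j}$ to $\Sigma^{d+d',j+j'}$. By \eqref{map},
\begin{equation}\label{LH}
\|T_\ft(a,\bu)\|_{\cX\cap L^2}\lesssim\theta^{-1}\lambda^d\ve D\qquad\text{if }\ft\in\Sigma^{d,11}.
\end{equation}

A \emph{high-high term} is a finite sum $\mathbf H$ of expressions
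\begin{equation*}
\psi'\big(m_1P_{>c\lambda}U^{\iota_1}\cdot m_2P_{>c\lambda}U^{\iota_2}\big),
\end{equation*}
where $m_i\in\cS^1$ and $\psi'$ is a vector multiplier, supported in $|\xi|\approx\lambda$, with kernel of mass $O(1)$. Define $\mathbf S$ by replacing each expression with
\begin{equation*}
\sum_\iota\pi_\iota\psi'\,T_{1/(i\Phi)}\big(m_1P_{>c\lambda}U^{\iota_1},m_2P_{>c\lambda}U^{\iota_2}\big),\qquad\Phi=\iota\Lambda(\zeta+\xi)-\iota_1\Lambda(\zeta)-\iota_2\Lambda(\xi).
\end{equation*}
Then $\cK\mathbf S-\mathbf H$ consists of $\cK'\mathbf S$ and of terms in which one $U^\pm$ is replaced by $(\partial_t\pm i\Lambda)U^\pm$. We estimate these in $L^1L^2$ by $L^3L^6\times L^{3/2}L^3$, using Lemmas~\ref{Phase}(i) and \ref{Exp}. Each of the two high-frequency inputs gains $\lambda^{-M}$, and at most $8$ derivatives are lost in total. Using also \eqref{crude} and $L^\infty L^2\cap L^3L^6\subset L^4_{t,y}$, we get
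\begin{equation}\label{HH}
\|\mathbf H\|_{L^2}+\|\mathbf S\|_{\cX\cap L^2}+\|\cK\mathbf S-\mathbf H\|_{\cX'}\lesssim\ve^2\lambda^{8-2M}\lesssim\ve D .
\end{equation}

\smallskip
{\bf Step 2. The localized equation.} We claim that for every cutoff $\psi$,
\begin{equation}\label{loc}
\cK\psi\bu=\sum T_\ft(a,\bu)+\mathbf H+\mathbf F,\qquad\ft\in\Sigma^{0,1},\quad\|\mathbf F\|_{\cX'}\lesssim\theta^{-1}\ve D,
\end{equation}
where the sum is finite. Indeed $\cK\psi\bu=[\cK',\psi]\bu+\psi\cK\bu$, and by \eqref{sys}
\begin{equation}\label{Ku}
\cK\bu=\big(0,\ \lambda^{-1}Q+\lambda^{-1}\dv(P_{>c\lambda}G\,\nabla\ell)\big)-P_{>c\lambda}\beta\cdot\nabla\bu .
\end{equation}

The commutator involves $\bu$ only at frequencies $\approx\lambda$. For a coefficient $f$,
\begin{equation*}
[f,\psi]u(y)=\int\check\psi(h)\int_0^1h\cdot\nabla f(y-sh)\,u(y-h)\,ds\,dh,
\end{equation*}
which gains $(\theta\lambda)^{-1}$. So $G^{(1)}$ produces low-high terms in $\Sigma^{0,1}$. The coefficients $\beta$ and $G-G^{(1)}$, whose gradients are of type II, contribute to $\mathbf F$.

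We expand \eqref{Ku} by Lemma~\ref{Exp}(ii) and apply $\psi$.

\emph{Quadratic terms.} Split both inputs at frequency $c\lambda$. This gives low-high terms in $\Sigma^{0,1}$ and a high-high term.

\emph{Cubic terms.} Each has an inner pair of inputs under one $\cR$, and a third, outer input. Call an input high if its frequency is above $c\lambda/4$. At least one input is high. If two are, the $L^1L^2$ norm is $O(\ve^3\lambda^{8-2M})$, as in \eqref{HH}. Otherwise the high input has frequency $\approx\lambda$, and there are two cases.
\begin{itemize}
\item The high input is the outer one. Then only $\lambda^{-1}Q^{(3)}$ contributes, because $P_{>c\lambda}$ annihilates the inner pair in the other terms. The inner pair is of type II.
\item The high input is an inner one. Then $\cR$ acts at frequency $\approx\lambda$, through an integrable kernel, and the other two inputs are of type I.
\end{itemize}
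In both cases the derivatives on the high input are compensated, either by the explicit factor $\lambda^{-1}$ or by the inverse derivative in $P_{>c\lambda}\beta^{(2)}$. By \eqref{map}, the $\cX'$ norm is $O(\ve^2D)$.

\emph{Remainders.} Let $Q'$, $G'$, $\beta'$ be the remainders in Lemma~\ref{Exp}(ii). Their contribution in $L^1L^2$ is at most a constant times
\begin{equation*}
R_\lambda=\int_0^T\Big(\lambda^{-1}\sum_{\lambda'\approx\lambda}\|Q'_{\lambda'}\|_{L^2}+\alpha\|P_{>c\lambda}(G',\beta')\|_{L^2}\Big)dt .
\end{equation*}
By Minkowski's inequality, $\|\lambda^NR_\lambda\|_{\ell^2}\lesssim\int\ve\alpha^3\,dt\le\ve^4$. We take $\gamma_\lambda=\lambda^{-1}+\ve^{-4}\lambda^NR_\lambda$. This proves \eqref{loc}.

Now let $\psi=\lambda\Lambda^{-1}\chi$, which is a cutoff, and
\begin{equation*}
\mathbf f=\chi\bu+i\lambda^{-1}\cL\psi\bu .
\end{equation*}
Then $\|\mathbf f-\bw^0\|_{\cX\cap L^2}\lesssim\ve D$. We have $\cK\cL=\cL\cK+[\cD,\cL]$. So \eqref{DL}, \eqref{LH} and \eqref{HH} show that $\cK\mathbf f$ also has the form \eqref{loc}.

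\smallskip
{\bf Step 3. The action of $\cK$ on low-high terms.} For $a=\cR U^{\iota_0}$ set
\begin{equation*}
\partial\fs=-i\iota_0\Lambda(\zeta)\fs+\fs\cL_0(\xi)-\cL_0(\zeta+\xi)\fs .
\end{equation*}
We claim that if $\fs\in\Sigma^{0,9}$ is scalar, or if $\fs\in\Sigma^{-1,10}$, then
\begin{equation}\label{act}
\|\cK T_\fs(a,\bu)-T_{\partial\fs}(a,\bu)\|_{\cX'}\lesssim\theta^{-2}\ve D .
\end{equation}
Define $T_\fs(a,\cdot)$ by the kernels in \eqref{ker}. The difference in \eqref{act} equals
\begin{equation*}
T_\fs\big((\partial_t+i\iota_0\Lambda)a,\bu_*\big)+T_\fs(a,\cK\bu_*)+\big[\cK'T_\fs(a,\bu_*)-T_\fs(a,\cK'\bu_*)\big].
\end{equation*}
The first term is controlled by the type II bound, since $\sum_\mu\mu^{9-10}<\infty$ and $\mu\lesssim\lambda$. For the second, Step 2 gives $\|\cK\bu_*\|_{L^2+\cX'}\lesssim\theta^{-1}\ve D$, and we apply \eqref{map}.

If $\fs\in\Sigma^{-1,10}$, the two terms in the bracket are controlled separately by \eqref{map}. If $\fs$ is scalar, it commutes with the matrices in $\cK'$, and by Leibniz' rule the bracket contains two kinds of terms. In the first kind, one or two derivatives fall on $a^\mu$ instead of $\bu_*$. In the second kind, a coefficient of $\cK'$ appears as the difference of its values at $y$ and $y-h'$. This produces its gradient and a factor $|h'|$, which is worth $(\theta\lambda)^{-1}$. In both cases the factor $\lambda$ in $\cK'$ is compensated, and $\bu_*$ is multiplied by two functions of type I. Since $\sum_\mu\mu^{9+2-12}<\infty$, we obtain \eqref{act}.

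If $\fs\in\Sigma^{0,9}$ is scalar, then $\partial\fs\in\Sigma^{0,10}$. So \eqref{DL}, \eqref{LH} and \eqref{act} also give
\begin{equation}\label{act2}
\big\|\cK\,\lambda^{-1}\cL T_\fs(a,\bu)-\lambda^{-1}\cL_0T_{\partial\fs}(a,\bu)\big\|_{\cX'}\lesssim\theta^{-2}\ve D .
\end{equation}

\smallskip
{\bf Step 4. Removing the quadratic terms.} Given $\ft\in\Sigma^{0,1}$, the equation $\partial\fs=\ft$ is solved by
\begin{equation*}
\fs=\sum_{\iota,\iota'}\frac{\pi_\iota(\zeta+\xi)\,\ft\,\pi_{\iota'}(\xi)}{i\Phi},\qquad\Phi=\iota\Lambda(\zeta+\xi)-\iota_0\Lambda(\zeta)-\iota'\Lambda(\xi).
\end{equation*}
By Lemma~\ref{Phase}(ii), the terms with $\iota\ne\iota'$ lie in $\Sigma^{-1,2}$, and those with $\iota=\iota'$ lie in $\Sigma^{0,9}$. In the latter we replace $\pi_\iota(\xi)$ by $\pi_\iota(\zeta+\xi)$, at the cost of a symbol in $\Sigma^{-1,10}$. We then use $\pi\ft\pi=\tr(\pi\ft)\pi$, valid for any rank one projection $\pi$. This gives
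\begin{equation*}
\fs=\fs_1+\lambda^{-1}\cL_0(\zeta+\xi)\fs_2+\fs_3,
\end{equation*}
with $\fs_1,\fs_2\in\Sigma^{0,9}$ scalar and $\fs_3\in\Sigma^{-1,10}$. Apply this to each low-high term in $\cK\mathbf f$. Let $\mathbf S$ correspond to the high-high term in $\cK\mathbf f$, and set
\begin{equation*}
\bw=\mathbf f-\mathbf S-\sum\big(T_{\fs_1}+\lambda^{-1}\cL T_{\fs_2}+T_{\fs_3}\big)(a,\bu).
\end{equation*}
By \eqref{LH}, \eqref{HH}, \eqref{act} and \eqref{act2},
\begin{equation}\label{wfinal}
\|\bw-\bw^0\|_{\cX\cap L^2}\lesssim\theta^{-1}\ve D,\qquad\|\cK\bw\|_{\cX'}\lesssim\theta^{-2}\ve D .
\end{equation}

\smallskip
{\bf Step 5. The charge.} Write $\bw=(w_1,w_2)$, $\cK\bw=(F_1,F_2)$, and $\mathsf m=-\Im(\bar w_1w_2)$. Because $G_*$ is real and symmetric,
\begin{equation*}
\partial_t\mathsf m+\dv\big(\beta_*\mathsf m+\lambda^{-1}\Im(\bar w_1G_*\nabla w_1)\big)=\mathsf m\dv\beta_*-\Im(\bar F_1w_2+\bar w_1F_2).
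\end{equation*}
This is \eqref{law}, with $\bw'=\bw-\bw^0$ and
\begin{equation*}
g=|\bw'|+\lambda^{-1}|\nabla\bw'|+(|\beta_*|+|G_*-I|)w^* .
\end{equation*}
The stated bounds follow from \eqref{wfinal}, \eqref{map}, and the fact that $\dv\beta_*$ is of type II.
\end{proof}

\subsection{Estimates}

Let $X^2=\sum_{\lambda\ge1}\lambda^{2N}\|U_\lambda\|_\cX^2$. This is finite, because the solution is smooth. By \eqref{crude} and \eqref{boot}, $\sum_{\lambda\ge1}\lambda^{2N}D_\lambda^2\lesssim X^2+\ve^2$.

First take $\theta=1$ and $\chi=P_\lambda$, and integrate \eqref{law}:
\begin{equation}\label{en}
\|U_\lambda\|_{L^\infty L^2}^2\lesssim\|U_\lambda(0)\|_{L^2}^2+\ve D_\lambda^2 .
\end{equation}

Next let $\kappa\le c_0\lambda$ and $\theta=c_0\jb{\kappa}^{-2}$. Split $P_\lambda$ into $O(\theta^{-2})$ cutoffs, each supported in a ball of radius $\theta\lambda$. Apply Lemma~\ref{Law} and Lemma~\ref{Trans} to each piece, and use the triangle inequality for $I_\kappa^{1/2}$. The total loss is $\jb{\kappa}^5\theta^{-3}\theta^{-4}$, so
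\begin{equation}\label{bil}
I_\kappa(U_\lambda)\lesssim\jb{\kappa}^{19}b_\kappa^2\big(\|U_\lambda\|_{L^\infty L^2}^2+\ve D_\lambda^2\big).
\end{equation}

Let $V\in\mathfrak V$. Write $V=V'+V''$, where in $V'$ both inputs are replaced by their projections $P_{\le c_0\lambda}$. By \eqref{boot}, $b_\kappa\le\ve\jb{\kappa}^{-25}$. So Lemma~\ref{Prod} and \eqref{bil} give
\begin{equation*}
\begin{split}
\iint|V'||U_\lambda|^2&\lesssim\Big(\sum_\kappa\kappa^{1/2}\jb{\kappa}^{12+19/2-25}\Big)^2\big(\|U_\lambda\|_{L^\infty L^2}^2+\ve D_\lambda^2\big)\\
&\lesssim\|U_\lambda\|_{L^\infty L^2}^2+\ve D_\lambda^2 .
\end{split}
\end{equation*}
On the other hand,
\begin{equation*}
\iint|V''||U_\lambda|^2\le\|V''\|_{L^{3/2}L^3}\|U_\lambda\|_{L^3L^6}\|U_\lambda\|_{L^\infty L^2}\lesssim\ve^2\lambda^{12-2M-N}\le\ve^2\lambda^{-2N-1}.
\end{equation*}
Together with \eqref{en}, these bounds give $X^2\lesssim\ve^2+\ve X^2$. Hence $X\lesssim\ve$ and $\sum\lambda^{2N}D_\lambda^2\lesssim\ve^2$. The two claims of Proposition~\ref{Energy} now follow from \eqref{en} and \eqref{bil}. \qed

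\section{Proof of Proposition \ref{Disp}}\label{S4}

\subsection{A linear estimate}

Let
\begin{equation*}
\beta_{[\kappa]}=\beta^{(2)}(P_{\le\kappa}\tU,P_{\le\kappa}\tU),\qquad\nu_-=\min(\nu,1).
\end{equation*}
For dyadic $\nu$ define
\begin{equation*}
\|w\|_{S_\nu}^2=\|w\|_{L^\infty L^2}^2+\jb{\nu}^{-2}\|w\|_{L^3L^6}^2+\ve^{-2}\nu_-\sup_{h,\ \kappa\le c_0\nu_-}\iint|\tau_h\beta_{[\kappa]}||w|^2,
\end{equation*}
and $\|F\|_{S_\nu'}=\sup\{\iint|F||w|:\|w\|_{S_\nu}\le1\}$. These norms are again monotone and translation invariant.

\begin{lemma}\label{Lin}
Let $w$ have Fourier support in $\nu/8\le|\xi|\le8\nu$, and let $F=(\partial_t+i\Lambda)w$. Then
\begin{equation}\label{lin1}
\sum_{\kappa\le c_0\nu_-}I_\kappa(w)\lesssim\nu_-^{-1}\ve^2[w]^2 .
\end{equation}
If the support lies in $\nu/2\le|\xi|\le2\nu$, then also
\begin{equation}\label{lin2}
\|w\|_{S_\nu}+[w]\lesssim\|w(0)\|_{L^2}+\|F\|_{S_\nu'}.
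\end{equation}
\end{lemma}

\begin{proof}
We have the identity
\begin{equation*}
\partial_t\Re(\bar w\Lambda w)+\dv\Im(\bar w\nabla w)=\Re(\bar F\Lambda w+\bar w\Lambda F).
\end{equation*}
Split $w$ into $O(1)$ pieces with Fourier supports in balls of radius $c_0\nu/2$. Apply the identity to each piece, and then Lemma~\ref{Trans} with $g=0$. This gives $\nu_-I_\kappa(w)\lesssim b_\kappa^2[w]^2$, and \eqref{lin1} follows. By \eqref{drift},
\begin{equation}\label{lin3}
\|w\|_{S_\nu}\lesssim[w]+\jb{\nu}^{-1}\|w\|_{L^3L^6}.
\end{equation}

We bound the last term by duality. Given $H\in L^{3/2}L^{6/5}$, let $\phi$ solve $(\partial_t+i\Lambda)\phi=\sum_{\nu/2\le\nu'\le2\nu}H_{\nu'}$ with $\phi(T)=0$. Lemma~\ref{Phase}(iii) gives
\begin{equation*}
[\phi]+\jb{\nu}^{-1}\|\phi\|_{L^3L^6}\lesssim\jb{\nu}\|H\|_{L^{3/2}L^{6/5}}.
\end{equation*}
By \eqref{lin3}, $\|\phi\|_{S_\nu}$ obeys the same bound. Since $\iint w\bar H=-\int w(0)\bar\phi(0)-\iint F\bar\phi$, it follows that
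\begin{equation*}
\jb{\nu}^{-1}\|w\|_{L^3L^6}\lesssim\|w(0)\|_{L^2}+\|F\|_{S_\nu'}.
\end{equation*}
Finally, the $L^2$ identity gives $[w]^2\lesssim\|w(0)\|_{L^2}^2+\|F\|_{S'_\nu}\|w\|_{S_\nu}$. Combining these bounds with \eqref{lin3} proves \eqref{lin2}.
\end{proof}

\subsection{Estimates}

Let $\mathcal F=(\partial_t+i\Lambda)\tU$. We will show that
\begin{equation}\label{goal}
\sum_\nu\jb{\nu}^{2(N-5)}\|\mathcal F_\nu\|_{S_\nu'}^2\lesssim\ve^6 .
\end{equation}
The bound on $Z_0$ then follows from \eqref{lin2}. To get \eqref{var}, let $\phi_j=\int_{t_j}^{t_{j+1}}e^{it\Lambda}\mathcal F_\nu\,dt$ and $\phi=\sum_j\mathbf 1_{[t_j,t_{j+1})}e^{-it\Lambda}\phi_j$. By \eqref{lin2},
\begin{equation*}
\|\phi\|_{S_\nu}^2\lesssim\sum_j\|\phi_j\|_{L^2}^2=\iint\mathcal F_\nu\bar\phi .
\end{equation*}
So $\sum_j\|\phi_j\|_{L^2}^2\lesssim\|\mathcal F_\nu\|^2_{S'_\nu}$, and we sum over $\nu$.

\smallskip
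{\bf Step 1.} Call a term \emph{acceptable} if it is $O(\ve^3)$ in $L^{3/2}W^{N-4,6/5}$. Such a term satisfies \eqref{goal}. This follows from $\|F\|_{S'_\nu}\le\jb{\nu}\|F\|_{L^{3/2}L^{6/5}}$ and the Littlewood--Paley and Minkowski inequalities. Elements of $\cO_3^{N-4}$ are acceptable. By Lemma~\ref{Exp}(iv), it remains to treat $\cM(\beta,U)$.

The gradient of $\beta-\beta^{(2)}(\tU,\tU)$ lies in $\cO_3^{N-4}$. By the Sobolev inequality, this field is $O(\ve\alpha^2)$ in $W^{N-4,3}$, so its contribution is acceptable.

Let $c_1=c_0/4$. In $\beta^{(2)}(\tU,\tU)-\beta_{[c_1]}$, one input has frequency above $c_1$. We put $|\nabla|^{-1}$ on that input, by \eqref{null}. The difference then lies in $\cO_2^{N-4}$, and its contribution is acceptable.

Finally, $\|\beta_{[c_1]}\|_{L^6}\lesssim\|\nabla\beta_{[c_1]}\|_{L^{3/2}}\lesssim\ve\alpha$. So $\cM(\beta_{[c_1]},P_{\le1}(U-\tU))$ is acceptable.

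Set $f^\nu=\tU_\nu$ for $\nu\le1$, and $f^\nu=U_\nu$ for $\nu\ge2$. We are left with
\begin{equation}\label{left}
\sum_\nu\cM(\beta_{[c_1]},f^\nu)=\sum_{\nu\le1}\ \sum_{c_1\nu<\kappa\le c_1}\cM(\beta_{[\kappa]}-\beta_{[\kappa/2]},\tU_\nu)+\sum_\nu\cM(\beta_{[c_1\nu_-]},f^\nu).
\end{equation}

\smallskip
{\bf Step 2.} In the first sum in \eqref{left} all frequencies are $O(1)$. By \eqref{null},
\begin{equation*}
\|\beta_{[\kappa]}-\beta_{[\kappa/2]}\|_{L^{3/2}L^3}\lesssim\ve\kappa^{-1}\|\tU_\kappa\|_{L^3L^6}.
\end{equation*}
By Schur's test, the norm of this sum in $L^{3/2}L^{6/5}$ is at most a constant times
\begin{equation*}
\ve\sum_{\nu\lesssim\kappa\le 1}\frac\nu\kappa\|\tU_\kappa\|_{L^3L^6}\,b_\nu\lesssim\ve^3 .
\end{equation*}
So the first sum is acceptable.

\smallskip
{\bf Step 3.} The $\nu$-th term of the second sum contributes only to $\mathcal F_{\nu'}$ with $\nu/4\le\nu'\le4\nu$. For these $\nu'$ we have $c_1\nu_-\le c_0\nu'_-$. By the Cauchy--Schwarz inequality, the definition of $S_{\nu'}$ and \eqref{drift},
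\begin{equation*}
\|P_{\nu'}\cM(\beta_{[c_1\nu_-]},f^\nu)\|_{S'_{\nu'}}\lesssim\ve\,\nu\,\nu_-^{-1/2}\Big(\sum_{\kappa\le c_1\nu_-}I_\kappa(f^\nu)\Big)^{1/2}.
\end{equation*}
For $\nu\le1$ the right side is $O(\ve^2b_\nu)$, by \eqref{lin1}. For $\nu\ge2$ we use the second bound in Proposition~\ref{Energy}. In both ranges the resulting sum in \eqref{goal} is $O(\ve^6)$. This completes the proof. \qed

\section{Technical estimates}\label{S5}

We begin with the linear flow. In the next lemma $\Phi=\iota\Lambda(\zeta+\xi)-\iota_1\Lambda(\zeta)-\iota_2\Lambda(\xi)$, with any choice of signs.

\begin{lemma}\label{Phase}
(i) We have $T_{1/\Phi}(f,g)=T_0(\Lambda^2f,\Lambda^2g)$, where the bilinear multiplier $T_0$ has an integrable kernel.

(ii) Let $1\le\mu\lesssim\lambda$. Localize $1/\Phi$ smoothly to $\jb{\zeta}\approx\mu$, $|\zeta|\ll|\xi|\approx\lambda$, and let $K$ be the resulting kernel. Then $\int|K|(1+\lambda|h'|)\,dh\,dh'$ is $O(\mu^8)$ if $\iota=\iota_2$, and $O(\mu/\lambda)$ otherwise.

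(iii) If $w$ has Fourier support in $|\xi|\lesssim\nu$ and $t_0\in[0,T]$, then
\begin{equation*}
\|w\|_{L^\infty L^2}+\jb{\nu}^{-1}\|w\|_{L^3L^6}\lesssim\|w(t_0)\|_{L^2}+\jb{\nu}\|(\partial_t+i\Lambda)w\|_{L^{3/2}L^{6/5}}.
\end{equation*}
\end{lemma}

\begin{proof}
By \cite[Lemma 5.1]{IP}, $|\Phi|^{-1}\lesssim\min(\jb{\zeta},\jb{\xi},\jb{\zeta+\xi})$ and $|\nabla\Phi|\lesssim|\Phi|$. Derivatives of $\Lambda$ of order at least two are $O(\jb{\xi}^{-1})$. Hence all derivatives of $\Phi$ are $O(|\Phi|)$, and all derivatives of $1/\Phi$ are $O(\min(\jb{\zeta},\jb{\xi}))$. Thus $\jb{\zeta}^{-2}\jb{\xi}^{-2}\Phi^{-1}\in H^3(\R^4)$, which gives (i).

In (ii), if $\iota=\iota_2$, then $|\partial_\zeta^a\partial_\xi^b\Phi|\lesssim\mu\lambda^{-|b|}$ for $b\ne0$. Hence $|\partial_\zeta^a\partial_\xi^b\Phi^{-1}|\lesssim\mu^{1+2|b|}\lambda^{-|b|}$. If $\iota\ne\iota_2$, then $|\Phi|\approx\lambda$ and $|\partial_\zeta^a\partial_\xi^b\Phi^{-1}|\lesssim\lambda^{-1-|b|}$. The integral is at most $C\lambda^{-1}\|\jb{h}^2\jb{\lambda h'}^3K\|_{L^2}$. We apply Plancherel's theorem with $|a|\le2$ and $|b|\le3$; the support of the symbol has measure $O(\mu^2\lambda^2)$.

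Part (iii) is the Strichartz estimate \cite{KT} for the pair $(3,6)$. It follows from the dispersive bound $\|P_{\le\nu}e^{-it\Lambda}\|_{L^1\to L^\infty}\lesssim\jb{\nu}^2|t|^{-1}$, which costs $\jb{\nu}^{2/3}$ on each side.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Exp}]
(i) The first two claims follow from $\alpha\lesssim\ve$ and Mikhlin's theorem. For products we use Leibniz' rule. One of the factors carries at most $s/2\le s-7$ derivatives. By the second bound in the definition of $\cO_k^s$ and the Sobolev inequality, that factor is $O(\alpha^k)$ in $L^q$ for $\max(6/k,2)\le q\le\infty$. H\"older's inequality then gives the claim. The same proof applies to the operator $T_0$ of Lemma~\ref{Phase}.

(ii) We have $\|A\|_{H^N}\lesssim\ve$. So multiplication by $A$ has norm $O(\ve)$ on each space that appears in the definition of $\cO_k^s$, for $s\le N$. Thus \eqref{hodge} can be solved by a Neumann series. It shows that $\nabla z$ and $\nabla_xz=(I+A)\nabla z$ lie in $\cO_k^s$ whenever $\dc\nabla_xz$ does.

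By Moser's inequality $e^\ell-1\in\cO_1^N$, and $\dot\ell\in\cO_1^{N-1}$. Taking $z=E,v,\beta$ in turn gives the claims for $A$, $B$ and $\nabla\beta$. The expansions follow by substituting \eqref{hodge} into itself, using (i), and applying Taylor's formula to the smooth functions of $(\ell,A)$ that appear in $G$ and $Q$.

(iii) The first bound follows from $\|\beta\|_{L^6}\lesssim\|\nabla\beta\|_{L^{3/2}}$ and $\|\nabla\beta\|_{H^{N-1}}\lesssim\ve\alpha$. The second follows from $\|\beta\|_{L^\infty}^2\lesssim\|\nabla\beta\|_{L^{3/2}}\|\nabla\beta\|_{L^3}$.

(iv) By (iii) and Leibniz' rule, multiplication by $\beta$ maps $\cO_1^s$ to $\cO_2^s$ for $N-2\le s\le N-1$. Also $\Gamma\in\cO_2^{N-2}$ and $\Gamma-\Gamma^{(2)}\in\cO_3^{N-2}$. The first claim follows from \eqref{eqU}.

By Lemma~\ref{Phase}(i), the bilinear operator in \eqref{NF} loses three derivatives. This gives the second claim. When we apply $\partial_t+i\Lambda$ to \eqref{NF}, the term $i\Lambda^{-1}\Gamma^{(2)}$ cancels. What remains is $-\cM(\beta,U)$, $i\Lambda^{-1}(\Gamma-\Gamma^{(2)})$, and the same bilinear operator with one input $(\partial_t\pm i\Lambda)U^\pm\in\cO_2^{N-1}$. This gives the third claim.
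\end{proof}

The next lemma is the bilinear estimate. The only information about the slow wave that it uses is the size of $b_\kappa$.

\begin{lemma}\label{Trans}
There is an absolute dyadic constant $c_0>0$ with the following property. Let $\kappa\le c_0\nu$, $\theta\le c_0\jb{\kappa}^{-2}$, and $\nu/8\le|\xi_0|\le8\nu$. Let $w\in L^\infty L^2$ have Fourier support in the ball $B(\xi_0,\theta\nu)$. Assume that $\partial_t\mathsf m+\dv\mathsf j=\mathsf r$, where
\begin{equation*}
\mathsf m=\Lambda_0^{-1}\Re(\bar w\Lambda w)+\mathsf m',\qquad\mathsf j=\Lambda_0^{-1}\Im(\bar w\nabla w)+\mathsf j'
\end{equation*}
for a constant $\Lambda_0\approx\jb{\nu}$. Assume also that $|\mathsf m'|+|\mathsf j'|\lesssim w^*g+g^2$, where $w^*=|w|+\nu^{-1}(|\nabla w|+|\Lambda w|)$, and $g=0$ if $\nu<1$. Then
\begin{equation*}
\min(\nu,1)\,I_\kappa(w)\lesssim\jb{\kappa}^5b_\kappa^2\big(\|\mathsf m\|_{L^\infty L^1}+\|\mathsf r\|_{L^1_{t,y}}+\|g\|_{L^2_{t,y}}^2\big).
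\end{equation*}
\end{lemma}

\begin{proof}
After multiplying by a constant, we may assume that $\Lambda_0=\Lambda(\xi_0)$. Let $e=\xi_0/|\xi_0|$ and $s=|\xi_0|/\Lambda(\xi_0)\approx\min(\nu,1)$. Write $u^\flat(t,z)$ for the integral of $u(t,\cdot)$ over the line $y\cdot e=z$. With $f=\tU_\kappa$, set
\begin{equation*}
(u,u')_h=\int_0^T\!\!\int_\R u^\flat(t,z+h)\,u'^{\,\flat}(t,z)\,dz\,dt,\qquad I=\sup_{h\in\R}\,(|f|^2,|w|^2)_h<\infty .
\end{equation*}
Since $k_\sigma(y)\le\sigma^2\jb{\sigma y\cdot e}^{-4}$, we have $I_\kappa(w)\lesssim I$. So it suffices to bound $I$.

Suppose that $f_1,f_2$ are convolutions of $f$, and $w_1,w_2$ are convolutions of $w$, with kernels of masses $a_1,\dots,a_4$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
(|f_1f_2|,|w_1w_2|)_h\le a_1a_2a_3a_4\,I .
\end{equation}

For the slow wave we use the energy and momentum densities
\begin{equation*}
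\mathfrak e=\tfrac12\big(|\Lambda f|^2+|\nabla f|^2+|f|^2\big),\qquad\mathfrak p=\Im(\overline{\Lambda f}\,\nabla f).
\end{equation*}
They satisfy $|\mathfrak p|\le\mathfrak e-\frac12|f|^2$. With $F=(\partial_t+i\Lambda)f$, a direct computation gives
\begin{equation*}
\partial_t\mathfrak e+\dv\mathfrak p=\mathfrak r:=\Re\big(\overline{\Lambda f}\Lambda F+\nabla\bar f\cdot\nabla F+\bar fF\big).
\end{equation*}
By the definition of $b_\kappa$ and Bernstein's inequality in the variable $z$,
\begin{equation*}
\|\mathfrak e\|_{L^\infty L^1}+\|\mathfrak r\|_{L^1}\lesssim\jb{\kappa}^2b_\kappa^2,\qquad\|\mathfrak e^\flat\|_{L^\infty}\lesssim\jb{\kappa}^3b_\kappa^2 .
\end{equation*}
We differentiate $\iint_{z<z'+h}\mathfrak e^\flat(t,z)\,\mathsf m^\flat(t,z')\,dz\,dz'$ in time and integrate over $[0,T]$. This gives
\begin{equation}\label{inter}
\big|(\mathfrak e,\mathsf j\cdot e)_h-(\mathfrak p\cdot e,\mathsf m)_h\big|\lesssim\jb{\kappa}^2b_\kappa^2\big(\|\mathsf m\|_{L^\infty L^1}+\|\mathsf r\|_{L^1}\big).
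\end{equation}

On $B(\xi_0,\theta\nu)$, the multipliers $\Lambda(\xi)-\Lambda(\xi_0)$ and $\xi-\xi_0$ are given by kernels of mass $O(\theta\nu)$. So by \eqref{CS}, replacing $\mathsf m-\mathsf m'$ with $|w|^2$ and $(\mathsf j-\mathsf j')\cdot e$ with $s|w|^2$ changes the left side of \eqref{inter} by $O(\theta s\jb{\kappa}^2I)=O(c_0sI)$. The resulting main term is $(s\mathfrak e-\mathfrak p\cdot e,|w|^2)_h$, and
\begin{equation*}
s\mathfrak e-\mathfrak p\cdot e\ge\tfrac s2|f|^2-(1-s)|\mathfrak p| .
\end{equation*}
Since $1-s\lesssim\jb{\nu}^{-2}$, \eqref{CS} gives
\begin{equation*}
(1-s)(|\mathfrak p|,|w|^2)_h\lesssim\jb{\nu}^{-2}\kappa\jb{\kappa}I\lesssim c_0sI .
\end{equation*}
We take the supremum over $h$ and choose $c_0$ small. Then
\begin{equation*}
sI\lesssim\jb{\kappa}^2b_\kappa^2\big(\|\mathsf m\|_{L^\infty L^1}+\|\mathsf r\|_{L^1}\big)+\sup_h\,(\mathfrak e,w^*g+g^2)_h .
\end{equation*}
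If $g\ne0$, then $s\approx1$. In that case
\begin{equation*}
(\mathfrak e,g^2)_h\lesssim\jb{\kappa}^3b_\kappa^2\|g\|_{L^2}^2,\qquad(\mathfrak e,w^*g)_h\lesssim(\jb{\kappa}^2I)^{1/2}(\mathfrak e,g^2)_h^{1/2}.
\end{equation*}
Absorbing $I^{1/2}$ completes the proof.
\end{proof}

The last lemma allows a Riesz transform to act on a product of slow waves, without a logarithmic loss.

\begin{lemma}\label{Prod}
Let $m_0\in\cS^0$ and $m_1,m_2\in\cS^d$. For any $w$ and $h$,
\begin{equation}\label{prod}
\iint\big|\tau_hm_0\big(m_1\tU^\pm_{\kappa_1}\cdot m_2\tU^\pm_{\kappa_2}\big)\big|\,|w|^2\lesssim\prod_{i=1}^2\kappa_i^{1/2}\jb{\kappa_i}^dI_{\kappa_i}(w)^{1/2}.
\end{equation}
Moreover, for $\kappa\le1$,
\begin{equation}\label{drift}
\iint|\tau_h\beta_{[\kappa]}|\,|w|^2\lesssim\sum_{\kappa'\le\kappa}I_{\kappa'}(w).
\end{equation}
\end{lemma}

\begin{proof}
Let $f_i=\jb{\kappa_i}^{-d}m_i\tU^\pm_{\kappa_i}$, so that $|f_i|^2\lesssim k_{\kappa_i}*|\tU_{\kappa_i}|^2$.

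If $\kappa_1$ and $\kappa_2$ are not comparable, then $f_1f_2$ has frequency $\approx\max(\kappa_1,\kappa_2)$, and $m_0$ acts through an integrable kernel. We use the Cauchy--Schwarz inequality and $\iint|\tau_hf_i|^2|w|^2\lesssim\kappa_iI_{\kappa_i}(w)$.

If $\kappa_1\approx\kappa_2$, we decompose the output into dyadic frequencies $\sigma\lesssim\kappa_1$. Then
\begin{equation*}
|P_\sigma m_0(f_1f_2)|\lesssim\prod_i\big(k_\sigma*|f_i|^2\big)^{1/2}.
\end{equation*}
So frequency $\sigma$ contributes $O\big(\sigma\prod_iI_{\kappa_i}(w)^{1/2}\big)$. Summing over $\sigma$ proves \eqref{prod}.

For \eqref{drift}, we use \eqref{null} to put $|\nabla|^{-1}$ on the input of higher frequency. By \eqref{prod}, the left side is at most a constant times
\begin{equation*}
\sum_{\kappa_1,\kappa_2\le\kappa}\frac{\sqrt{\kappa_1\kappa_2}}{\max(\kappa_1,\kappa_2)}\,I_{\kappa_1}(w)^{1/2}I_{\kappa_2}(w)^{1/2}.
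\end{equation*}
Schur's test completes the proof.
\end{proof}

\end{document}
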